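# Spatial epidemics on an infinite time horizon: the scaling limit determines the epidemic threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lalley proved that critical spatial SIS and SIR epidemics on $\mathbb Z$ converge, on bounded rescaled time intervals, to super-Brownian motions with killing. Lalley and Zheng treated SIR in dimensions 2 and 3. We extend the measure-valued convergence to arbitrary village size and infection range, and then to an infinite time horizon. The rescaled critical infection probability converges to the critical value of the limit process, and away from this value the probability of surviving forever converges. This proves conjectures of Lalley–Perkins–Zheng and of Frei–Perkins. It gives the exact second-order asymptotics of $p_c$ for spread-out bond percolation in dimensions 2 and 3, and for spread-out oriented percolation in dimension $1+1$.

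## 1. Introduction

### 1.1 The models and their limits

Place $N\ge1$ individuals at each site of $\mathbb Z^d$. Let $\mathcal N\subset\mathbb Z^d$ be either $\{|z|_\infty\le R\}$ with $R\ge1$, or Lalley's neighbourhood $\{|z|_1\le1\}$. The neighbours of an individual at $z$ are the $V=N|\mathcal N|$ individuals in $z+\mathcal N$. At each time step, each infected individual contacts each neighbour independently with probability $p$, and then recovers. Let $\xi_t$ be the infected set at time $t$.

* **SIS** ($d=1$): $\xi_{t+1}$ consists of all individuals contacted. This is oriented percolation, and is the rule in the standard coupling of [1].
* **SIR** ($d=1,2,3$): $\xi_{t+1}$ consists of the individuals contacted who were never infected before. This is the exploration of a bond percolation cluster.

Let $p_c$ be the infimum of the $p$ for which the epidemic started from one individual survives forever with positive probability.

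All limits are taken along an arbitrary sequence of pairs $(N,\mathcal N)$ with $V\to\infty$. Let $\sigma^2$ be the variance of one coordinate of a uniform point of $\mathcal N$. Choose odd integers
$$k\sim (N\sigma)^{2/3}\ \text{(SIS)},\qquad k\sim(N\sigma^d)^{2/(6-d)}\ \text{(SIR)},\qquad h\sim\sigma\sqrt k .$$
Writing $z(v)$ for the site of $v$, put $X^V_t=k^{-1}\sum_{v\in\xi_{\lfloor kt\rfloor}}\delta_{z(v)/h}$.

The limit is the continuous measure-valued process solving the martingale problem
$$X_t(\varphi)=\mu(\varphi)+\int_0^tX_s\big(\tfrac12\Delta\varphi+(\theta-\kappa_s)\varphi\big)ds+M_t(\varphi),\qquad\langle M(\varphi)\rangle_t=\int_0^tX_s(\varphi^2)ds. \tag{1}$$
For SIS, $\kappa_s$ is half the density of $X_s$. For SIR, $\kappa_s$ is the local time $L_s$, the density of $\int_0^sX_r\,dr$.

Call $\mu$ *admissible* if it is finite, nonzero and compactly supported, and in addition:

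* for SIS, $\mu$ has a continuous density;
* for SIR with $d=2,3$, the function $\int_0^t(g_s*\mu)(x)\,ds$ is jointly continuous, where $g_s$ is the heat kernel.

We use the following known facts, for admissible $\mu$.

**(F1)** Super-Brownian motion $\bar X$ with drift $\theta$ (the case $\kappa=0$) is the limit of the corresponding branching random walks [13]. It has a jointly continuous local time [14], and in the SIS case a jointly continuous density [15]. Its support is bounded on bounded time intervals [13].

**(F2)** Problem (1) has exactly one solution law for which $\kappa$ is a.s. bounded on bounded time intervals. This is Dawson's Girsanov theorem, applied up to the time $\kappa$ exceeds a given level. See [3, Lemma 2.1 and Theorem 2.2], and [7, 8] for the SIS equation.

**(F3)** Let $\rho_\mu(\theta)=P(X_t\ne0\text{ for all }t)$. There is $\theta_c$, independent of $\mu$, such that $\rho_\mu(\theta)=0$ for $\theta<\theta_c$ and $\rho_\mu(\theta)>0$ for $\theta>\theta_c$. One has $0<\theta_c<\infty$ for SIS [7] and for SIR with $d=2,3$. For SIR with $d=1$, $\theta_c=\infty$ [3].

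### 1.2 Previous results

Convergence to (1) was proved for the nearest-neighbour village model by Lalley [1] for $d=1$ and by Lalley and Zheng [2] for $d=2,3$; see [3] for $\theta\neq0$. These results require regularity of the discrete initial states. For $N=1$ and $R\to\infty$, convergence of SIR was conjectured by Frei and Perkins [4], who report an unpublished proof by Zheng for $d=2$. Hong [6] treated continuous-time SIR for $d\ge4$, and Mueller and Tribe [8] treated the one-dimensional contact process.

These theorems concern bounded time intervals and do not locate $p_c$. For range-$R$ bond percolation, Penrose [12] proved $Vp_c\to1$. For $d=2,3$, the best bounds I know are
$$cR^{1-d}\le Vp_c-1\le CR^{1-d},$$
due to Frei and Perkins [4] and to Hong [5] respectively. That the exact constant is given by $\theta_c$ was conjectured in [3, §2.2] for the village model and in [4, §1.2] for the range-$R$ model. Exact constants are known above the upper critical dimension [11]. For the one-dimensional long-range contact process the order $R^{-2/3}$ is known [9], and the corresponding conjecture is in [10].

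### 1.3 New results

**Theorem 1.** Suppose that $k(Vp-1)\to\theta\in\mathbb R$ and that $X_0^V\to\mu$ weakly, with $\mu$ admissible. Then $X^V$ converges in law in $D([0,\infty),M_F(\mathbb R^d))$ to the solution of (1).

**Theorem 2 (main theorem).**

(a) $k(Vp_c-1)\to\theta_c$.

(b) Under the hypotheses of Theorem 1, if $\theta\ne\theta_c$, then
$$P(\xi_t\ne\emptyset\text{ for all }t)\longrightarrow\rho_\mu(\theta).$$

In particular, $Vp_c-1$ is asymptotic to the following quantities. In each row, $\theta_c$ is the critical value of the corresponding problem (1).

| Model | Lalley's villages, $N\to\infty$ | $N=1$, $R\to\infty$ |
|---|---|---|
| SIS, $d=1$ | $(3/2)^{1/3}\,\theta_c\,N^{-2/3}$ | $3^{1/3}\,\theta_c\,R^{-2/3}$ |
| SIR, $d=2$ | $(5/2)^{1/2}\,\theta_c\,N^{-1/2}$ | $\sqrt3\,\theta_c\,R^{-1}$ |
| SIR, $d=3$ | $(7/2)\,\theta_c\,N^{-2/3}$ | $3\,\theta_c\,R^{-2}$ |

The factors $\sqrt3$ and $3$ disappear in the normalisation $\Delta/6$ used in [4].

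Theorem 1 concerns measures, whereas [1] obtains uniform convergence of densities under its stronger hypotheses. We do not treat continuous-time models, or the case $\theta=\theta_c$ of (b).

The main work is a renormalisation that is uniform in $V$. Its outline follows Grimmett–Marstrand [17] and Bezuidenhout–Grimmett [18]. Their fully open "seeds" have vanishing probability as $V\to\infty$, so, like Martineau and Tassion [19], we do without them. We replace them by sets of large random-walk capacity, detected by Poisson clouds of trajectories as in random interlacements [20]. The key new estimate is Proposition 7.

## 2. Percolation and basic estimates

We treat both models as directed percolation.

* For SIR, the vertices are the individuals, with a directed edge to every neighbour. The position of $v$ is $z(v)/h\in\mathbb R^\nu$, where $\nu=d$.
* For SIS, the vertices are pairs $(v,t)$ with $t\in\mathbb Z$. There is an edge from $(v,t)$ to $(w,t+1)$ for every neighbour $w$ of $v$. The position is $(z(v)/h,t/k)\in\mathbb R^\nu$, where $\nu=2$.

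Reversing all edges gives an isomorphic graph. Distances between positions are in the sup norm. Edges have length $O(k^{-1/2})$.

Give the edges independent exponential variables $U_e$ of mean $V$. Call $e$ *$\theta$-open* if $U_e\le\beta:=1+\theta/k$, so that $p=1-e^{-\beta/V}$. We have $V\asymp k^{3/2}$ for SIS and $V\asymp k^{3-d/2}$ for SIR. Hence $k(Vp-1)=\theta+o(1)$, and we may use this parametrisation.

The *cluster* of $A$ in $\Omega$ is the set of vertices reached from $A$ by open paths in $\Omega$. The *backward cluster* is defined with edges reversed. The epidemic $\xi_j$ is the set of vertices at open-graph distance $j$ from $\xi_0$.

For $y\in\mathbb Z^\nu$, let $\Lambda_m(y)$ be the set of vertices within distance $m+\frac12$ of $y$. Put $\Lambda_m=\Lambda_m(0)$. The *cubes* $Q_y=\Lambda_0(y)$ partition the vertices, and $|Q_y|\sim k^3$.

All parameters $\theta$ lie in a fixed bounded interval. Constants $c,C$ are uniform in $\theta$ and $V$. Every estimate is asserted for large $V$, where "large" may depend on constants already fixed. We use the Harris and BK inequalities freely.

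### Random walk

Put $J(u,v)=1/V$ if $(u,v)$ is an edge, and $0$ otherwise. This kernel is doubly stochastic. Let $(W_i)$ be its random walk and $G=\sum_{n=0}^kJ^n$. For a kernel $f$, write $f(S,S')=\sum_{u\in S,v\in S'}f(u,v)$.

Let $\hat J(\zeta)=|\mathcal N|^{-1}\sum_{z\in\mathcal N}e^{i\zeta\cdot z/h}$ on $\mathbb T=[-\pi h,\pi h]^d$. This is a product of Dirichlet kernels, or $(1+2\sum_i\cos(\zeta_i/h))/(2d+1)$. The usual bounds for these functions give
$$k(1-|\hat J(\zeta)|)\ge c\min(|\zeta|^2,k),\qquad\int_{\mathbb T}\hat J^2\le Ck^{d/2},\qquad\int_{\mathbb T}|\hat J|\le Ck^{d/2}(\log k)^d. \tag{2}$$
Fourier inversion yields $J^n(u,v)\le C/(Vn^{d/2})$ for $n\geq1$, and the local central limit theorem for $n\asymp k$. The latter implies, for fixed $r\ge2$,
$$\sum_{n\le rk}J^n(u,v)\ge c_rk^{-2} \tag{3}$$
whenever $v$ is within distance $r$ of $u$ and, for SIS, at least one unit of rescaled time later. Hoeffding's maximal inequality gives
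$$P\big(\operatorname{diam}\{W_0,\dots,W_n\}\ge r\big)\le Ce^{-cr^2k/n}\qquad(1\le n\le k). \tag{4}$$

For $1\le n=O(k)$ and all $u,v$,
$$\sum_{\substack{0\le i,j\le n\\ i+j\ge1}}\ \sum_wJ^i(u,w)J^j(v,w)\le\frac Ck\sqrt{\frac nk}. \tag{5}$$
For SIR the left side is at most $CV^{-1}\sum_{s\le2n}s^{1-d/2}$. For SIS at most one $j$ contributes for each $i$, and its term is at most $C/(V\sqrt{\max(i,j)})$. Both bounds give (5). In particular, $G(u,v)\le C/k$ for $u\ne v$.

For SIR we also have
$$kV^{-1}\sum_{1\le j\le Ck}j^{-d/2}\to0. \tag{6}$$
So a walk of $O(k)$ steps is self-avoiding with probability $1-o(1)$. For SIS this is automatic.

### Arms

An *$n$-arm* is an open self-avoiding path of $n$ steps. Let $a_n$ be the probability that one starts at a given vertex $v$. Condition on the edges out of $v$, and apply Harris's inequality to the arms from its neighbours that avoid $v$. This gives
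$$a_{n+1}\le1-(1-pa_n)^V\le\beta a_n-ca_n^2 .$$
Therefore
$$a_n\le C/n\qquad(1\le n\le k). \tag{7}$$

### Pairs

Let $\xi_j$ be the set at open-graph distance $j$ from $A$, possibly within a subgraph, and put $K_n=\bigcup_{j\le n}\xi_j$. In a breadth-first forest, two ancestral lines are either disjoint or share only an initial segment. A union bound gives the tree-graph estimate (cf. [21]), for $i,j=O(k)$:
$$P(w\in\xi_i,w'\in\xi_j)\le C\,J^i(A,w)J^j(A,w')+C\sum_{l\le i\wedge j}\sum_vJ^l(A,v)J^{i-l}(v,w)J^{j-l}(v,w').$$
Suppose $|A|=O(k)$ and $1\le n=O(k)$. Summing and using (5) and (6) gives
$$E\,(J+JJ^{\mathsf T})(K_n,K_n)\le C\sqrt{nk},\qquad E\,G(K_n,K_n)\le Ck^2, \tag{8}$$
$$\sum_{j\le n}E\,(J+J^2)(\xi_j,\xi_j)=o(k)\quad\text{for SIR}. \tag{9}$$
For the second bound in (8), put $G_n=\sum_{i\le n}J^i$. By (5), $GG_n^{\mathsf T}(w,v)\le\mathbf 1_{w=v}+C/k$, so the entries of $G_nGG_n^{\mathsf T}$ are bounded.

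## 3. Proof of Theorem 1

In this section $J$ is the symmetric kernel on individuals in both models, and sets are identified with their indicator functions. We work on a fixed interval $[0,t_0]$, and all $o_P(1)$ terms are uniform on it.

Realise each contact as a Poisson$(\beta/V)$ number of attempts. This dominates $X^V$ by a branching random walk converging to $\bar X$. In particular, compact containment holds and $\max_s|\xi_s|=O_P(k)$.

**Decomposition.** Let $\lambda_s=J\xi_s$. Given the past, the individuals $w$ are infected at time $s+1$ independently, with probabilities $q_s(w)=1-e^{-\beta\lambda_s(w)}$. For SIR this is multiplied by $\mathbf 1_{w\notin K_s}$. Thus
$$\xi_{s+1}=\beta J\xi_s-b_s+m_{s+1},\qquad b_s=\beta\lambda_s-q_s\ge0, \tag{10}$$
where the $m_{s+1}(w)$ are conditionally independent and centred. Summing expectations gives $E\sum_s\|b_s\|_1\le Ck$. Also $\max_{s,w}\lambda_s(w)\le\max_s|\xi_s|/V=o_P(1)$.

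For a trigonometric polynomial $\varphi$, we have $k(\beta J\varphi-\varphi)\to\frac12\Delta\varphi+\theta\varphi$ uniformly. Hence
$$X^V_t(\varphi)=X_0^V(\varphi)+\int_0^tX_s^V(\tfrac12\Delta\varphi+\theta\varphi)\,ds-I_t(\varphi)+M^V_t(\varphi)+o_P(1), \tag{11}$$
where $I_t(\varphi)=k^{-1}\sum_{s<\lfloor kt\rfloor}\langle b_s,\varphi\rangle$.

For real $\varphi$, the martingale $M^V(\varphi)$ has bracket
$$k^{-2}\sum_{s<\lfloor kt\rfloor}\langle q_s(1-q_s),\varphi^2\rangle=\int_0^tX^V_s(\varphi^2)ds+o_P(1).$$
Its increments have fourth moments $O(k^{-2})$. So it is $C$-tight and bounded in $L^4$.

**The interaction term.** Fix $\varphi(x)=e^{i\chi\cdot x}$. Write $\hat f(\zeta)=\sum_vf(v)e^{i\zeta\cdot z(v)/h}$, and use the same sign convention for Fourier transforms of measures.

For SIS, $b_s=(\frac12+o_P(1))\lambda_s^2$ and $Nh\sim k^2$. Parseval's identity gives
$$I_t(\varphi)=\frac{1+o(1)}{4\pi k^3}\sum_{s<\lfloor kt\rfloor}\int_{\mathbb T}(\hat J\hat\xi_s)(\chi-\zeta)\,(\hat J\hat\xi_s)(\zeta)\,d\zeta+o_P(1). \tag{12}$$

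For SIR, $b_s=\beta\lambda_sK_s+O(\lambda_s^2)$, and the error is negligible by (9). Since $J$ is symmetric and $\varphi$ changes by $O(k^{-1/2})$ along an edge,
$$\Big|\sum_{s\le n}\langle\varphi K_s,J\xi_s\rangle-\tfrac12\langle\varphi K_n,JK_n\rangle\Big|\le Ck^{-1/2}J(K_n,K_n)+\sum_{s\le n}J(\xi_s,\xi_s).$$
The right side is $o_P(k)$ by (8) and (9). As $Nh^d\sim k^3$, Parseval's identity gives, with $n=\lfloor kt\rfloor-1$,
$$I_t(\varphi)=\frac{1+o(1)}{2(2\pi)^dk^4}\int_{\mathbb T}\hat K_n(\chi-\zeta)\hat J(\zeta)\hat K_n(\zeta)\,d\zeta+o_P(1). \tag{13}$$

**High frequencies.** The variables
$$Z=k^{-1}\Big(2\max_s|\xi_s|+|\beta-1|\sum_s|\xi_s|+\sum_s\|b_s\|_1\Big)$$
are tight. Below, $Z_\zeta$ denotes a variable with $EZ_\zeta^2\le C$ uniformly in $\zeta$.

For SIR, summing (10) gives
$$(1-\hat J)\hat K_n=\hat\xi_0-\hat\xi_{n+1}+(\beta-1)\hat J\hat K_n-\sum_{s\le n}\hat b_s+\sum_{s\le n}\hat m_{s+1}.$$
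By Doob's inequality,
$$k^{-2}\max_n|\hat K_n(\zeta)|\le\frac{Z+Z_\zeta}{k(1-\hat J(\zeta))}.$$

For SIS, solving (10) gives
$$\hat\xi_s=\hat J^s\hat\xi_0+\sum_{j<s}\hat J^{s-1-j}\big((\beta-1)\hat J\hat\xi_j-\hat b_j+\hat m_{j+1}\big).$$
Use orthogonality for the martingale terms, and Young's inequality $\ell^2*\ell^1\subset\ell^2$ for the others. Then
$$\Big(k^{-3}\sum_s|\hat\xi_s(\zeta)|^2\Big)^{1/2}\le\frac{Z+Z_\zeta}{\sqrt{k(1-\hat J(\zeta)^2)}}.$$

Put $\alpha=1$ for SIR and $\alpha=\frac12$ for SIS, so that $4\alpha>d$. Let $H\ge2|\chi|+1$. If $\zeta\in\mathbb T$ and $|\zeta|>H$, then $\chi-\zeta$ is at distance at least $|\zeta|/2$ from $2\pi h\mathbb Z^d$. By (2), the contribution of $|\zeta|>H$ to (12) or (13) is therefore at most a factor, tight in both $V$ and $H$, times
$$\int_{\mathbb T\cap\{|\zeta|>H\}}\frac{|\hat J(\zeta)|\,d\zeta}{\min(|\zeta|^2,k)^{2\alpha}}\le CH^{d-4\alpha}+Ck^{d/2-2\alpha}(\log k)^d .$$
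Consequently $\sup_t|I_t(\varphi)-\Phi^H_t(X^V)|\to0$ in probability, as $V\to\infty$ and then $H\to\infty$. Here, for SIS and SIR respectively,
$$\Phi_t^H(X)=\frac1{4\pi}\int_0^t\!\!\int_{|\zeta|\le H}\!\hat X_s(\chi-\zeta)\hat X_s(\zeta)\,d\zeta\,ds,\qquad \Phi_t^H(X)=\frac1{2(2\pi)^d}\int_{|\zeta|\le H}\!\hat L_t(\chi-\zeta)\hat L_t(\zeta)\,d\zeta,$$
with $\hat L_t=\int_0^t\hat X_s\,ds$.

**The limit.** The processes $\Phi^H(X^V)$ are Lipschitz in $t$, with tight Lipschitz constants. So $I(\varphi)$ and $X^V(\varphi)$ are $C$-tight. By Jakubowski's criterion [13, Theorem II.4.1], so is $X^V$.

Any limit point $X$ can be coupled so that $X\le\bar X$. By (F1), its $\kappa$ exists, and is bounded and compactly supported on $[0,t_0]$. By Plancherel's theorem, as $H\to\infty$, $\Phi^H_t(X)$ tends to $\int_0^tX_s(\kappa_s\varphi)ds$ for SIS, and to $\frac12\int\varphi L_t^2\,dx$ for SIR.

For SIR, the domination $X_s(dx)ds\le\bar L(ds,x)dx$ shows that $L_t(x)$ has a version continuous and nondecreasing in $t$. The chain rule then gives $\frac12\int\varphi L_t^2\,dx=\int_0^tX_s(L_s\varphi)ds$.

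Passing to the limit in (11) yields (1) for trigonometric polynomials. Bounded pointwise approximation of $\varphi$ and $\Delta\varphi$ extends it to $C_c^2$. Now (F2) identifies the limit. ∎

## 4. First consequences

Assume the hypotheses of Theorem 1. By (7), the survival probability is at most $E\min(1,CX^V_t(1))$ for every $t$. Let $V\to\infty$ and then $t\to\infty$ to obtain
$$\limsup P(\xi\text{ survives})\le\rho_\mu(\theta). \tag{14}$$
This proves Theorem 2(b) for $\theta<\theta_c$. For SIR with $d=1$ we have $p_c=1$, so that case is complete. Assume from now on that $\nu\ge2$.

Choose an integer $m_0$ with $\operatorname{supp}\mu\subset[-m_0,m_0]^d$. Then for every fixed $\ell$,
$$\liminf P(\xi_0\cap\Lambda_{m_0}\to\Lambda_\ell^c)\ge\rho_\mu(\theta). \tag{15}$$
Indeed, by Theorem 1, a $\lfloor tk\rfloor$-arm starts in $\xi_0\cap\Lambda_{m_0}$ with probability at least $\rho_\mu(\theta)-o(1)$. If this arm stays in $\Lambda_\ell$, then at least $(t-3)k$ vertices of $\Lambda_\ell$ have disjoint incoming and outgoing $k$-arms. By BK and (7), the expected number of such vertices is at most $C\ell^\nu k$. Apply Markov's inequality and let $t\to\infty$.

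**The lower bound in Theorem 2(a).** Let $\beta_c\ge1$ correspond to $p_c$. We use the mean-field bound of Duminil-Copin and Tassion [16]:
$$P(o\to\infty)\ge1-\beta_c/\beta\qquad(\beta>\beta_c). \tag{16}$$
Their proof applies to directed edges, as follows. For finite $S\ni o$, put
$$\phi(S)=p\sum P(o\to u\text{ in }S),$$
the sum being over edges $(u,w)$ leaving $S$. If $\phi(S)<1$, iterating BK shows that there is no percolation. So $\phi\ge1$ when $\beta>\beta_c$.

Let $f(\beta)=P(o\to\Lambda_\ell^c)$, and let $\mathcal S$ be the set of vertices from which $\Lambda_\ell^c$ cannot be reached. The event $\{\mathcal S=S\}$ is independent of the edges inside $S$. Russo's formula gives
$$f'=(Vp)^{-1}E[\phi(\mathcal S);\,o\in\mathcal S]\ge(1-f)/\beta .$$
Integrating and letting $\ell\to\infty$ gives (16).

Next, for $u\ne v$,
$$P(u\to\infty,\ v\to\infty)\le C/k^2. \tag{17}$$
To see this, take an infinite open self-avoiding path $\gamma$ from $u$ and a $k$-arm from $v$. If the arm misses $\gamma$, or first meets it at $\gamma_i$ with $i\ge k$, then $u$ and $v$ have edge-disjoint $k$-arms. Otherwise there are disjoint paths of at most $k$ steps from $u$ and $v$ to a common vertex, and a further disjoint $k$-arm from that vertex. BK, (5) and (7) give (17).

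Suppose that $\beta_c\le1+(\theta-\varepsilon)/k$ along a subsequence, where $\theta<\theta_c$ and $\varepsilon>0$. Take $\xi_0$ as in Theorem 1, so that $|\xi_0|\asymp k$. By (16), (17) and the second moment method, the survival probability at level $\theta$ is bounded away from zero. This contradicts (14). Hence
$$\liminf k(Vp_c-1)\ge\theta_c. \tag{18}$$

## 5. Long open paths carry capacity

For a vertex set $S$ and $Y\subset\mathbb R^\nu$, define
$$\operatorname{cap}(S)=k^{-3}\sum_vP_v(W_i\in S\text{ for some }0\le i<k),\qquad\operatorname{Cap}(S,Y)=\sum_{y\in Y\cap\mathbb Z^\nu}\operatorname{cap}(S\cap Q_y).$$
Capacity is increasing, subadditive, and unchanged by reversing the edges. By (4), $\frac12\le\operatorname{cap}(Q_y)\le C$. The first two moments of the number of visits to a finite set $S$ give
$$\frac{|S|^2}{2k^2G(S,S)}\le\operatorname{cap}(S)\le\frac{|S|}{k^2}. \tag{19}$$

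**Lemma 3.** For $s,\eta>0$ there is $\delta>0$ with the following property. If $A\subset\Lambda_2$ and $sk\le|A|\le k$, then the cluster of $A$ in $\Lambda_3$ has capacity at least $\delta$ with probability at least $1-\eta$.

*Proof.* Explore the cluster by generations $\xi_j$. Given the past, $|\xi_{j+1}|$ has variance at most $\beta|\xi_j|$ and mean $\beta|\xi_j|-b_j$, where
$$0\le b_j\le\beta J(\xi_j,K_j)+\beta J(\xi_j,\Lambda_3^c)+\beta^2JJ^{\mathsf T}(\xi_j,\xi_j).$$
For $n\le k$, (4) and (8) give $E\sum_{j<n}b_j\le C\sqrt{nk}$. With Doob's inequality,
$$E\max_{j\le n}\big||\xi_j|-|A|\big|\le C\sqrt{nk}.$$
Take $n=\lfloor tk\rfloor$ with $t=t(s,\eta)$ small. With probability at least $1-\eta/2$ we then have $|K_n|\ge stk^2/2$. By (8), $G(K_n,K_n)\le Ck^2/\eta$ with probability at least $1-\eta/2$. Apply (19). ∎

Call $Q_y$ *$\delta$-bad* if some $v\in Q_y$ has an open path to $\Lambda_1(y)^c$, while its cluster in $\Lambda_3(y)$ has capacity less than $\delta$. This event depends only on the edges in $\Lambda_3(y)$.

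**Lemma 4.** (a) For small $s>0$, the probability that some open self-avoiding path from $Q_0$ with at most $5sk$ steps has diameter at least 1 is at most $Ce^{-c/\sqrt s}$.

(b) For every $\eta>0$ there is $\delta>0$ such that $P(Q_0\text{ is }\delta\text{-bad})\le\eta$.

*Proof.* Let $1\le n\le k/2$. Suppose that for each self-avoiding path $\pi$ of $2n$ steps in $\Lambda_2$ we are given a decreasing event "$\pi$ is marked". The *windows* of a path $\gamma_0,\dots,\gamma_{5n}$ are the subpaths $\gamma_i,\dots,\gamma_{i+2n}$ with $n\le i\le2n$. In a $5n$-arm, each of these $n+1$ windows has a disjoint $n$-arm at each end. By Markov, Harris and BK,
$$P(\text{some }5n\text{-arm in }\Lambda_2\text{ has all windows marked})\le\frac{a_n^2}{n}\sum_\pi p^{2n}P(\pi\text{ marked}). \tag{20}$$

(a) Mark $\pi$ if its diameter is at least $r_n=(n/k)^{1/4}$. By (4) and (7), the right side of (20) is at most $C(k/n)^3e^{-c\sqrt{k/n}}$. The sum over powers of two $n\le sk$ is at most $Ce^{-c/\sqrt s}$. Outside these events, for each such $n$, the middle fifth of every $5n$-arm in $\Lambda_2$ has diameter less than $r_n$.

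Consider an $l$-arm from $Q_0$ with $l\le5sk$. We may stop it when its diameter reaches 1, so it lies in $\Lambda_2$. If $l<6$, its diameter is $o(1)$. Otherwise let $n_*$ be the largest power of two with $6n_*\le l$. Cover the index interval $[2,l-2]$ by:

* the intervals $[2n,3n]$, $[3n,4n]$ and their mirror images, for $n=1,2,4,\dots,n_*$;
* at most four more intervals of length $n_*$ in the middle.

Each interval is the middle fifth of a subarm. So the diameter is at most $8\sum_nr_n+o(1)\le Cs^{1/4}+o(1)<1$.

(b) Fix $s\le1/3$ so that the bound in (a) is at most $\eta/2$, and let $n=\lfloor sk\rfloor$. Mark $\pi$ if the cluster of its vertex set in $\Lambda_3$ has capacity less than $\delta$. If $Q_0$ is bad and the event in (a) fails, some $5n$-arm in $\Lambda_2$ has all windows marked. By (20), this has probability at most $Cs^{-3}\max_\pi P(\pi\text{ marked})$. By Lemma 3, that is at most $\eta/2$ for small $\delta$. ∎

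**Lemma 5.** For every $b>0$ there is $\delta>0$ such that, for all $y$ and $\ell\ge2$, the following holds with probability at least $1-e^{-b\ell}$. Every open path from $\Lambda_\ell(y)^c$ to $Q_y$ contains a vertex whose cluster $S$ in $\Lambda_{\ell+3}(y)$ satisfies $\operatorname{Cap}(S,\mathbb Z^\nu)\ge\delta\ell$.

*Proof.* Take the vertex at which the path last enters $\Lambda_\ell(y)$. The cubes visited from then on contain a chain of $\ell-1$ distinct, successively touching cubes, with centres at distance at least 2 from $y$. There are at most $C^\ell$ possible chains.

Cubes at mutual distance at least 7 are bad independently. So by Lemma 4(b), for small $\delta'$, with probability at least $1-e^{-b\ell}$ no such chain has more than half of its cubes $\delta'$-bad.

If $Q_{y'}$ is in the chain and is not bad, then $\operatorname{cap}(S\cap\Lambda_3(y'))\ge\delta'$, because the path later leaves $\Lambda_1(y')$. Each cube lies in at most $7^\nu$ of the boxes $\Lambda_3(y')$. Subadditivity finishes the proof. ∎

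## 6. A hitting estimate

Given an integer $m$, put $y^+=y+(m+8)e_\nu$, where $e_\nu$ is the last basis vector. Say that $y$ is *$\delta$-served* by $B$ if $\operatorname{cap}(B\cap\Lambda_{m+5}(y^+))\ge\delta$. For a given set $Y\subset\mathbb Z^\nu$, define the overlap
$$\operatorname{ov}_\delta(S,B)=\sum_{y\in Y}\operatorname{cap}(S\cap Q_y)\,\mathbf 1\{y\text{ is }\delta\text{-served by }B\}.$$

For disjoint $S,B\subset\Omega$, let $\Gamma_r(S,B)$ be the set of self-avoiding paths $\gamma=(\gamma_0,\dots,\gamma_l)$ in $\Omega$ such that:

* $\gamma_0\in S$, $\gamma_l\in B$, and the other vertices lie outside $S\cup B$;
* the length $|\gamma|=l$ is at most $rk$;
* $\sum_{i<j}G(\gamma_i,\gamma_j)\le r$.

**Lemma 6.** For every $m$ and $\delta>0$ there are $r\ge2m+13$ and $c>0$ such that, if $\Lambda_r(y)\subset\Omega$ for all $y\in Y$, then
$$\sum_{\gamma\in\Gamma_r(S,B)}V^{-|\gamma|}\ge ck^2\operatorname{ov}_\delta(S,B).$$

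*Proof.* Let $y\in Y$ be served and let $u\in Q_y$. Let $g(v)$ be the probability that the walk from $v$ hits $B\cap\Lambda_{m+5}(y^+)$ before step $k$. Then $\sum_vg(v)\ge\delta k^3$.

By (4), there is an integer $r_1=r_1(m,\delta)\geq2$ such that the vertices within distance $r_1$ of $u$ contribute at least $\delta k^3/2$. For SIS, any $v$ with $g(v)>0$ is at least one time unit later than $u$. So (3) gives
$$\sum_{i\le r_1k}E_ug(W_i)\ge ck .$$
Hence the walk from $u$ hits $B$ within $(r_1+1)k$ steps with probability at least $4q$, for some $q=q(m,\delta)>0$.

Over these steps, the expectation of $\sum_{i<j}G(W_i,W_j)\mathbf 1_{W_i\ne W_j}$ is bounded, by (5). For large $r$, each of the following events thus has probability at most $q$: this sum exceeds $r$; the walk leaves $\Lambda_r(y)$; the walk intersects itself.

If $u\in S$, consider the piece of the walk from its last visit to $S$ before hitting $B$, up to that hit. With probability at least $q$, this piece exists, belongs to $\Gamma_r(S,B)$, and lies in $\Lambda_r(y)$.

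Now use the measure $k^{-3}\sum_vP_v$ and the strong Markov property at the first visit to $S\cap Q_y$. The event that such a piece starts before step $(r_1+2)k$ has measure at least $q\operatorname{cap}(S\cap Q_y)$. Since $J$ is doubly stochastic, the event that a given $\gamma$ starts at a given step has measure $k^{-3}V^{-|\gamma|}$. Therefore
$$q\operatorname{cap}(S\cap Q_y)\le(r_1+2)k^{-2}\sum_{\gamma\in\Gamma_r(S,B),\ \gamma\subset\Lambda_r(y)}V^{-|\gamma|}.$$
Sum over the served $y$. Each $\gamma$ is counted at most $(2r+1)^\nu$ times. ∎

**Proposition 7.** For every $\varepsilon,\eta_0>0$ there is $\eta>0$ such that for every $m$ there are $r,M$ with the following property.

Let $\theta\ge\theta'+\varepsilon$, let $A\subset\Omega$ be finite vertex sets, and let $\alpha\ge\varepsilon/k$. Open the edges with tail in $A$ independently with probability $1-e^{-\alpha/V}$. Open any other edge if it is $\theta$-open. Let $K$ be the resulting cluster of $A$ in $\Omega$.

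Let $T\subset\Omega$ be a random set independent of the edges. Suppose that every $y\in Y$ satisfies $\Lambda_r(y)\subset\Omega\setminus T$ a.s. and, in ordinary percolation at level $\theta'$,
$$P_{\theta'}\big(\Lambda_m(y^+)\to T\text{ in }\Omega\big)\ge1-\eta. \tag{21}$$
Then
$$P\big(K\cap T=\emptyset,\ \operatorname{Cap}(K,Y)\ge M\big)\le\eta_0 .$$

*Proof.* We choose $\eta$ in Step 3, in terms of $\varepsilon$ and $\eta_0$ only.

Given $\eta$ and $m$, apply Lemma 4(b) to the reversed graph at level $\theta'$. Choose $\delta$ so that, with probability at least $1-\eta$, no cube centred at distance $m+2$ from $y^+$ is $\delta$-bad for that graph. A path as in (21) passes through one of these cubes. So each $y\in Y$ satisfies
$$P_{\theta'}(y\text{ is }\delta\text{-served by the backward cluster of }T\text{ in }\Omega)\ge1-2\eta. \tag{22}$$
Take $r$ from Lemma 6 applied with $m$ and $\delta/2$.

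For $S\subset\Omega$, let $B(S)$ be the $\theta'$-open backward cluster of $T\setminus S$ in $\Omega\setminus S$. Put $B=B(A)$. If $K\cap T=\emptyset$, then $K\cap B=\emptyset$, and consequently $B=B(K)$.

In Steps 1 and 2 we condition on $T$ and $B$. The edges with tail outside $B$ remain independent. Those from $\Omega\setminus(A\cup B)$ into $B$ are now open with probability $1-e^{-(\theta-\theta')/(kV)}$. The others keep their laws.

**Step 1: direct edges.** Reveal the cluster of $A$ in $\Omega\setminus B$. On $\{K\cap B=\emptyset\}$ it equals $K$, and all $VJ(K,B)$ edges from it to $B$ are closed. Hence
$$P\big(K\cap B=\emptyset,\ J(K,B)>bk\big)\le e^{-\varepsilon b}. \tag{23}$$
Fix $b$ so that this is at most $\eta_0/3$.

**Step 2: large overlap is unlikely.** Let $A\subset S\subset\Omega\setminus B$, and let $\gamma\in\Gamma_r(S,B)$ have length $l$ and first edge $e$. Let $E_{S,\gamma}$ be the intersection of the following events.

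1. When $e$ is deleted, the cluster of $A$ in $\Omega$ is $S$.
2. The path $\gamma$ is open.
3. For each $0<i<l$, there is no open path from $\gamma_i$ to $B\cup\{\gamma_{i+1},\dots,\gamma_{l-1}\}$ that uses no edge of $\gamma$ and has all vertices but the last in $\Omega\setminus(S\cup B)$.

These events depend on disjoint sets of edges. The first has probability at least $P(K=S)$.

Put $w(\gamma)=1$ if $\gamma_0\in A$, and $w(\gamma)=1/k$ otherwise. An edge out of $A$ or into $B$ is open with probability at least $c/(kV)$. Every other edge of $\gamma$ is open with probability at least $(1-C/k)/V$. So the second event has probability at least $ck^{-2}V^{-l}/w(\gamma)$.

The third event holds if all of the following decreasing events hold, for $0<i<j<l$.

* No $k$-arm in $\Omega\setminus(S\cup B)$ starts at $\gamma_i$. This fails with probability at most $C/k$, by (7).
* No path as in 3 with at most $k$ steps goes from $\gamma_i$ to $B$. This fails with probability at most $C/k$. Indeed, the last edge is open with probability at most $C/(kV)$, and the random-walk weights of paths stopped on hitting $B$ sum to at most 1.
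* No path as in 3 with at most $k$ steps goes from $\gamma_i$ to $\gamma_j$. This fails with probability at most $CG(\gamma_i,\gamma_j)\le C/k$.

By Harris's inequality and the definition of $\Gamma_r$, the third event has probability at least $e^{-Cr}$. Altogether,
$$w(\gamma)P(E_{S,\gamma})\ge ck^{-2}V^{-|\gamma|}P(K=S). \tag{24}$$

We claim that, in every configuration,
$$\sum_{S,\gamma}w(\gamma)\mathbf 1_{E_{S,\gamma}}\le r+1. \tag{25}$$
If the sum is nonzero, fix a shortest open path $\pi$ from $A$ to $B$ in $\Omega$. On $E_{S,\gamma}$, the only open edge from $S$ to $\Omega\setminus S$ is $e$. So $\pi$ uses $e$ and never returns to $S$. By event 3 and self-avoidance, $\pi$ then follows $\gamma$ to its end. Thus $\gamma$ is a terminal segment of $\pi$.

There are at most $rk$ such segments of length at most $rk$, and at most one starts in $A$. Moreover, $\gamma$ and the configuration determine $S$. This proves (25).

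Sum (24) over $S$ and $\gamma$, and use Lemma 6 and (25). We get $E[\operatorname{ov}_{\delta/2}(K,B);\,K\cap B=\emptyset]\le C$, with $C$ independent of $\Omega,A,T,Y$. So for large $M$,
$$P\big(K\cap B=\emptyset,\ \operatorname{ov}_{\delta/2}(K,B)\ge M/4\big)\le\eta_0/3. \tag{26}$$

**Step 3: the remaining case.** Now condition only on $K=S$, where $\operatorname{Cap}(S,Y)\ge M$. The set $T$ and the edges with tail outside $S$ keep their laws. Resample $U_e$ for the edges with tail in $S$, and let $\tilde B$ be the resulting $\theta'$-open backward cluster of $T$ in $\Omega$. By (22) and Markov's inequality,
$$P\big(\operatorname{ov}_\delta(S,\tilde B)<M/2\big)\le4\eta. \tag{27}$$

Let $\mathcal E$ be the event that $S\cap T=\emptyset$, $J(S,B(S))\le bk$ and $\operatorname{ov}_{\delta/2}(S,B(S))<M/4$. Condition further on $T$ and $B(S)$, and suppose that $\mathcal E$ holds.

Let $S'$ be the set of vertices of $S$ with a resampled $\theta'$-open edge into $B(S)$. Then $|S'|\le4bk$ with probability at least $\frac12$. The set $\tilde B\setminus B(S)$ is the backward cluster of $S'$ in $\Omega\setminus B(S)$, and the edges there are unrevealed.

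Given $|S'|\le4bk$, Harris's inequality shows that no $k$-arm in $\Omega\setminus B(S)$ ends in $S'$, with probability at least $(1-C/k)^{4bk}$. The expected number of vertices within $k$ backward steps of $S'$ is at most $Cbk^2$. Hence there are $H$ and $c_0>0$, depending only on $b$, such that
$$|\tilde B\setminus B(S)|\le Hk^2$$
with conditional probability at least $c_0$.

When this holds, (19) shows that at most $2(2m+11)^\nu H/\delta$ points $y$ are $\delta$-served by $\tilde B$ but not $\delta/2$-served by $B(S)$. For large $M$, this forces $\operatorname{ov}_\delta(S,\tilde B)<M/2$. By (27),
$$P(\mathcal E\mid K=S)\le4\eta/c_0 .$$
Take $\eta=c_0\eta_0/12$. Since $B=B(K)$ on $\{K\cap T=\emptyset\}$, this bound together with (23) and (26) proves the proposition. ∎

## 7. Renormalisation

Fix $\theta'>\theta_c$. In this section we pass to a subsequence along which $\pi_\ell=\lim P_{\theta'}(Q_0\to\Lambda_\ell^c)$ exists for every $\ell$.

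We use the boxes $D=[-L,L]^d$ for SIR and $D=[-L,L]\times[-L',L']$ for SIS. A *face* is a $(\nu-1)$-dimensional intersection of a facet of $D$ with a closed orthant. For SIS we use only the four faces in the upper half-plane: two sides and two halves of the top.

**Lemma 8.** There is a constant $C_0$ such that for every $\eta>0$ there is $m$ with the following property. For all large $L$, and then all large $V$, there is a box $D$, with $\sqrt L\le L'\le e^{C_0L}$ for SIS, such that every face $F$ satisfies
$$P_{\theta'}(\text{some open path in }2D\text{ from }\Lambda_m\text{ ends within distance }m+2\text{ of }F)\ge1-\eta .$$

*Proof.* Assume $\eta\le\frac12$ and put $\eta'=\eta^{24}$. By (15) and a union bound over the cubes of $\Lambda_{m_0}$, $\pi_\ell$ decreases to some $\pi>0$. Choose $\ell_0$ with $\pi_{\ell_0}-\pi\le\eta'\pi/8$.

The events $\{Q_y\to\Lambda_{\ell_0}(y)^c\}$ are finitely dependent. By Chebyshev's inequality, for large $m$, at least a fraction $\pi/2$ of the cubes of $\Lambda_m$ satisfy them, with probability at least $1-\eta'/4$. The expected fraction that satisfy them but do not reach $\Lambda_{\ell+m}(y)^c$ is at most $\eta'\pi/8+o(1)$. By Markov's inequality, for every fixed $\ell$ and large $V$,
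$$P_{\theta'}(\Lambda_m\to\Lambda_\ell^c)\ge1-\eta'. \tag{28}$$
For SIR there are at most 24 faces, all equivalent by symmetry. The claim then follows from (28) and Harris's inequality.

For SIS, take integers $t\in[\sqrt L,e^{C_0L}]$. Let $\mathrm{Top}(t)$ be the event that $\Lambda_m$ reaches time $t$ within the strip $|x_1|\le L$. Let $\mathrm{Side}(t)$ be the event that it reaches the outside of the strip by time $t$. By (28) and Harris's inequality,
$$P(\mathrm{Top}(t)^c)\,P(\mathrm{Side}(t)^c)\le\eta'. \tag{29}$$

On $\mathrm{Side}(\lceil\sqrt L\rceil)$, cut the path into pieces of $\lfloor5k/\sqrt L\rfloor$ steps. There are at most $L/4$ pieces, so one has diameter at least 1. By Lemma 4(a),
$$P\big(\mathrm{Side}(\lceil\sqrt L\rceil)\big)\le CL^{3/2}e^{-cL^{1/4}}<\tfrac12 .$$

Next consider a time slab $[j,j+1]$ of the strip. At its middle time step, the expected number of vertices with an incoming $\lfloor k/2\rfloor$-arm is at most $CLk$. By (7), Harris and Jensen, with probability at least $e^{-CL}$ none of them has an outgoing $\lfloor k/2\rfloor$-arm. In that case the slab is not crossed. Different slabs are independent, so $P(\mathrm{Top}(\lfloor e^{C_0L}\rfloor))\le\frac12$ for a suitable $C_0$.

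Let $L'+1$ be the least integer $t\ge\sqrt L$ with $P(\mathrm{Side}(t)^c)\le\sqrt{\eta'}$. The last two bounds and (29) give $\sqrt L\le L'\le e^{C_0L}$. By minimality and (29), $P(\mathrm{Top}(L')^c)\le\sqrt{\eta'}$. Reflection symmetry and Harris's inequality now handle each side and each half of the top. ∎

Put $D_0=10^{-3}D$. Given $M$, say that a vertex set $K$ is *seated at* $z\in\mathbb R^\nu$ if $\operatorname{Cap}(K,z+D_0)\ge M$.

Given $\varepsilon>0$, a *step from $z$* enlarges $K$ as follows. Let $\Omega$ be the set of vertices in $z+3D$. Open each edge with tail in $K$ with probability $1-e^{-\varepsilon/(kV)}$. Open each other edge if it is $(\theta'+\varepsilon)$-open. Add to $K$ the cluster of $K\cap\Omega$ in $\Omega$.

**Lemma 9.** For $\varepsilon,\eta_0>0$ there is $M$ such that, for all large $L$ and then all large $V$, a box $D$ as in Lemma 8 has the following property. If $K$ is seated at $z$ and $F$ is a face, then with probability at least $1-3\eta_0$ a step from $z$ gives a set seated at some $z'\in z+F+3D_0$.

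*Proof.* Take $\eta$ from Proposition 7. Take $m$ from Lemma 8 applied with $\eta/3$, and then $r,M$ from Proposition 7.

The set $F^*=z+F+3D_0$ is covered by $C_1$ sets $z'+D_0$ with $z'\in F^*$, where $C_1$ is an absolute constant. Put $u=1/(C_1M)$.

For each cube $Q$ centred in $F^*$, take an independent Poisson process of trajectories $(W_0,\dots,W_{k-1})$ with intensity $uk^{-3}\sum_vP_v$. Keep the vertices of $Q$ that they visit. Let $T$ be the union of these sets. Then
$$P(S\cap T=\emptyset)=e^{-u\operatorname{Cap}(S,F^*)}\quad\text{for every }S. \tag{30}$$

We verify (21) for $Y=(z+D_0)\cap\mathbb Z^\nu$. Let $\ell=\lfloor\min(L,L')/2000\rfloor$, with $L'=L$ for SIR. The bounds on $L'$ give $\ell\to\infty$ as $L\to\infty$, and $\log\operatorname{vol}(D)\le C\ell$. Apply Lemma 5 with large $b$. For large $L$, its conclusion holds simultaneously at all cubes meeting $z+3D$, with probability at least $1-\eta/3$.

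Combine this with Lemma 8, translated to $y^+$. With probability at least $1-2\eta/3$, the $\theta'$-cluster $S$ of $\Lambda_m(y^+)$ in $\Omega$ has $\operatorname{Cap}(S,F^*)\ge\delta\ell$. Here $\delta$ does not depend on $L$. By (30), condition (21) holds for large $L$. Also $\Lambda_r(y)\subset\Omega\setminus T$ for large $L$.

By Proposition 7, the enlarged set misses $T$ with probability at most $\eta_0$. If it is seated at none of the points $z'$, then by (30) it misses $T$ with conditional probability at least $e^{-1}$. The lemma follows. ∎

**Proposition 10.** For every $\theta>\theta'$ and $\eta_1>0$ there is $m$ such that, along the subsequence, $P_\theta(\Lambda_m\to\infty)\ge1-\eta_1$ for large $V$.

*Proof.* We use Lemma 9, with $\varepsilon$ and $\eta_0$ to be chosen. Measure each coordinate in units of the corresponding half-side of $D$. A successful step with face $F$ moves the seat by a vector of $F$, up to an error of $0.003$ in each coordinate.

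For $(i,j)\in\mathbb Z_+^2$ define a centre $z_{ij}$. For SIR it is $10ie_1+10je_2$. For SIS it is $(10(i-j),40(i+j))$.

Suppose the seat is within distance 2 of $z_{ij}$. We claim that at most 60 successful steps bring it within distance 2 of a prescribed target, $z_{i+1,j}$ or $z_{i,j+1}$. Let $w$ be the target minus the current seat.

* **SIR.** While $|w|_\infty>2$, use a face in the orthant of $w$, on the facet normal to a largest coordinate of $w$. The quantity $\sum_i(|w_i|-1)_+$ starts at most 13, and each step lowers it by more than $\frac12$.
* **SIS.** Use the side facing the target until $|w_1|\le1$. This takes at most 12 steps and leaves $25\le w_2\le43$. Then use the half of the top facing the target until $w_2\le1$. This takes at most 43 steps. It ends with $|w_1|\le1+43(0.003)\le2$ and $|w_2|\le1$.

Call this sequence of steps an *attempt*, and stop it at the first failed step. During an attempt the seat stays within distance 50 of the target.

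Start with $K$ equal to the union of the cubes centred in $D_0$. For large $L$ it is seated at $0$; declare $(0,0)$ reached. Proceeding in order of $i+j$, make one attempt along each of the two oriented edges out of each reached point. Declare the target reached if the attempt succeeds. Since $K$ only grows, earlier seats remain valid.

Any edge of the percolation graph lies in the region $\Omega$ of at most $H_0$ steps, where $H_0$ is an absolute constant. Give each edge $H_0$ additional independent Bernoulli variables with parameter $1-e^{-\varepsilon/(kV)}$. Use a new one in each step in which the edge lies in $\Omega$ and has its tail in $K$.

A step reveals $U_e$ only for edges whose tail is in the enlarged set. So at the start of every step, all the variables it uses are unrevealed, and Lemma 9 applies conditionally on the past. Each attempt therefore succeeds with conditional probability at least $1-180\eta_0$.

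The set of reached points thus dominates the cluster of the origin in oriented bond percolation on $\mathbb Z_+^2$ with this parameter. For small $\eta_0$, it is infinite with probability at least $1-\eta_1$. In that case $K$ becomes infinite.

Finally, the union of the $(\theta'+\varepsilon)$-open edges with all the additional variables is ordinary percolation at level $\theta'+(H_0+1)\varepsilon$. Take $\varepsilon=(\theta-\theta')/(H_0+1)$. The initial set lies in $\Lambda_m$ for some $m$ independent of $V$, because $L'\le e^{C_0L}$. ∎

## 8. End of the proof of Theorem 2

It suffices to prove the remaining inequalities along a further subsequence of any given subsequence. So we may use Proposition 10 at any prescribed level above $\theta_c$.

**(a)** For $\theta>\theta_c$, Proposition 10 gives percolation at level $\theta$ for large $V$. So $\limsup k(Vp_c-1)\le\theta_c$. Together with (18), this proves (a).

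**(b)** By (14), it remains to prove the lower bound for $\theta>\theta_c$. Let $\theta_V\to\theta$ be the level corresponding to $p$. Choose $\theta'\in(\theta_c,\theta)$, put $\varepsilon=(\theta-\theta')/2$, and let $\eta_0>0$.

Take $\eta$ from Proposition 7. By Proposition 10, choose $m$ with $P_{\theta'}(\Lambda_m\to\infty)\ge1-\eta$ for large $V$. Let $r,M$ be the corresponding constants in Proposition 7.

Let $K$ be the $\theta_V$-cluster of $A=\xi_0\cap\Lambda_{m_0}$. Put $Y=\{y\in\mathbb Z^\nu:|y|_\infty\le m_0+\ell+1\}$. By (15), $K$ leaves $\Lambda_{m_0+\ell}$ with probability at least $\rho_\mu(\theta)-o(1)$. Apply Lemma 5 at the $O(\ell^\nu)$ cubes centred on the boundary of $Y$, and put $Y'=\{y\in\mathbb Z^\nu:|y|_\infty\le m_0+2\ell+4\}$. For a large fixed $\ell$,
$$P\big(\operatorname{Cap}(K,Y')\ge M\big)\ge\rho_\mu(\theta)-\eta_0-o(1).$$

Now apply Proposition 7 to the set $Y'$, with $\alpha=1+\theta_V/k$, $\Omega=\Lambda_{j+1}$ and $T=\Lambda_{j+1}\setminus\Lambda_j$. Its hypotheses hold for all large $j$. If $K$ is finite, then for large $j$ it equals the cluster of $A$ in $\Omega$ and misses $T$. Letting $j\to\infty$ with $V$ fixed gives
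$$P\big(K\text{ finite},\ \operatorname{Cap}(K,Y')\ge M\big)\le\eta_0 .$$
Hence $\liminf P(\xi\text{ survives})\ge\rho_\mu(\theta)-2\eta_0$. Since $\eta_0$ is arbitrary, (b) follows. ∎

## References

1. S. Lalley, Spatial epidemics: critical behavior in one dimension. *Probab. Theory Related Fields* 144 (2009). arXiv:math/0701698.
2. S. Lalley, X. Zheng, Spatial epidemics and local times for critical branching random walks in dimensions 2 and 3. *Probab. Theory Related Fields* 148 (2010).
3. S. Lalley, E. Perkins, X. Zheng, A phase transition for measure-valued SIR epidemic processes. *Ann. Probab.* 42 (2014).
4. S. Frei, E. Perkins, A lower bound for $p_c$ in range-$R$ bond percolation in two and three dimensions. *Electron. J. Probab.* 21 (2016).
5. J. Hong, An upper bound for $p_c$ in range-$R$ bond percolation in two and three dimensions. arXiv:2107.14173.
6. J. Hong, Rescaled SIR epidemic processes converge to super-Brownian motion in four or more dimensions. arXiv:2309.08926.
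7. C. Mueller, R. Tribe, A phase transition for a stochastic PDE related to the contact process. *Probab. Theory Related Fields* 100 (1994).
8. C. Mueller, R. Tribe, Stochastic p.d.e.'s arising from the long range contact and long range voter processes. *Probab. Theory Related Fields* 102 (1995).
9. M. Bramson, R. Durrett, G. Swindle, Statistical mechanics of crabgrass. *Ann. Probab.* 17 (1989).
10. R. Durrett, E. Perkins, Rescaled contact processes converge to super-Brownian motion in two or more dimensions. *Probab. Theory Related Fields* 114 (1999).
11. R. van der Hofstad, A. Sakai, Critical points for spread-out self-avoiding walk, percolation and the contact process above the upper critical dimensions. *Probab. Theory Related Fields* 132 (2005).
12. M. Penrose, On the spread-out limit for bond and continuum percolation. *Ann. Appl. Probab.* 3 (1993).
13. E. Perkins, Dawson–Watanabe superprocesses and measure-valued diffusions. In *Lecture Notes in Math.* 1781 (2002).
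14. S. Sugitani, Some properties for the measure-valued branching diffusion processes. *J. Math. Soc. Japan* 41 (1989).
15. N. Konno, T. Shiga, Stochastic partial differential equations for some measure-valued diffusions. *Probab. Theory Related Fields* 79 (1988).
16. H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* 343 (2016).
17. G. Grimmett, J. Marstrand, The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London A* 430 (1990).
18. C. Bezuidenhout, G. Grimmett, The critical contact process dies out. *Ann. Probab.* 18 (1990).
19. S. Martineau, V. Tassion, Locality of percolation for Abelian Cayley graphs. *Ann. Probab.* 45 (2017).
20. A.-S. Sznitman, Vacant set of random interlacements and percolation. *Ann. of Math.* 171 (2010).
21. M. Aizenman, C. Newman, Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).
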